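\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\osc}{osc}

\title{De Giorgi--Nash--Moser theory for Kolmogorov equations
with measurable coefficients:\\ the infinite dimensional case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study the regularity of solutions of
$$(\partial_t+L)u+f(\cdot,\cdot,u,A^{1/2}\nabla u)=0,\qquad u_T=\phi,$$
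in infinitely many variables. Here $L$ generates the form
$\int\langle A\nabla u,\nabla v\rangle d\mu$, and $A$ is uniformly elliptic but only
measurable. For the uniform measure on a Hilbert cube $\prod_k[-a_k,a_k]$, or on the
torus with the same sides, we determine exactly when the theorems of De Giorgi, Nash
and Moser remain true. Put $R_d=\sum_{k\ge1}a_{d+k}/\sqrt k$. Harnack's inequality holds
for all such $A$ if and only if $R_0<\infty$. Solutions are continuous for all such $A$
if and only if $\limsup_d d^{-1}\log\log(1/R_d)=\infty$, and then the associated BSDE
represents $u$ at every starting point. For every nondegenerate Gaussian measure
continuity fails, even for some H\"older continuous $A$. We also show that, for each
fixed ellipticity ratio larger than one, the optimal De Giorgi--Nash exponent in $\R^d$
decays at an exponential rate in $d$, and no faster.
\end{abstract}

\noindent{\footnotesize{\bf Mathematics Subject Classification}: 31C25, 35R15, 35B65, 60H30}

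\noindent{\footnotesize{\bf Keywords}: Kolmogorov equations, Dirichlet forms, measurable
coefficients, Harnack inequality, heat kernel, logarithmic Sobolev inequality, backward
stochastic differential equations}

\section{Introduction}

Let $\mu$ be a probability measure on a separable Hilbert space $H$. This paper is about
the regularity of solutions of the backward system
\begin{equation}\label{pde}
(\partial_t+L)u+f(\cdot,\cdot,u,A^{1/2}\nabla u)=0,\qquad u_T=\phi,
\end{equation}
where $L$ is the generator of the Dirichlet form
\begin{equation}\label{form}
\cE(u,v)=\int\langle A\nabla u,\nabla v\rangle\,d\mu,\qquad Id\le A(x)\le\Lambda\,Id,
\end{equation}
and the symmetric coefficient $A$ is merely measurable. Zhu \cite{Z}, extending work of
Bally, Pardoux and Stoica \cite{BPS}, solved \eqref{pde} in $L^2(\mu)$ for these forms and
for non-symmetric perturbations of them, and represented the solution by a backward
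stochastic differential equation (BSDE). The representation holds outside an exceptional
set of starting points and gives no continuity. In $\R^d$ much more is known: by the
theorems of De Giorgi \cite{DG}, Nash \cite{N} and Moser \cite{Mo}, solutions are
continuous and positive harmonic functions satisfy Harnack's inequality. We ask whether
these theorems hold in infinite dimensions. The whole difficulty is already present for
$f=0$.

Most regularity results in Hilbert space need a constant or smooth second order
coefficient (see \cite{DZ}, \cite{FT}, and \cite{DFRV} for measurable drifts). For
Ornstein--Uhlenbeck operators, Bass and Gordina \cite{BG} showed that Harnack's inequality
can fail although bounded harmonic functions are continuous. The potential theory of the
Laplacian on the infinite dimensional torus is due to Berg \cite{Berg} and Bendikov
\cite{Be}. The work closest to ours is that of Bendikov and Saloff-Coste
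\cite{BS1,BS2}, who studied divergence form operators with measurable coefficients on
infinite products. They obtained bounded heat kernels and, under polynomial decay
assumptions on the factors, Gaussian estimates. To our knowledge, the continuity question
has remained open, and no sharp condition for Harnack's inequality with measurable
coefficients was known.

We answer both questions for the uniform measure on $K=\prod_k[-a_k,a_k]$, where
$a_1\ge a_2\ge\dots>0$ and $\sum a_k^2<\infty$, and for the corresponding torus. Put
\begin{equation}\label{gamma}
R_d=\sum_{k\ge1}\frac{a_{d+k}}{\sqrt k},\qquad
\gamma=\limsup_{d\to\infty}\frac1d\log^+\log^+\frac1{R_d}\in[0,\infty].
\end{equation}
Our main result, Theorem \ref{main}, is that
\begin{align*}
\text{Harnack's inequality holds for all uniformly elliptic }A
&\iff R_0<\infty,\\
\text{solutions are continuous for all uniformly elliptic }A
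&\iff\gamma=\infty .
\end{align*}
Thus two properties which go together in $\R^d$ are far apart in infinite dimensions. For
$a_k=1/k$, and even for $a_k=e^{-k}$, Harnack's inequality always holds, while continuity
fails for some $A$ arbitrarily close to the identity. When $\gamma=\infty$, the solution of
\eqref{pde} is continuous and its BSDE representation needs no exceptional set (Theorem
\ref{nonlinear}). For nondegenerate Gaussian measures the answer is always negative: there
are bounded harmonic functions which are continuous nowhere, and the Feller property fails
even for some $A$ that is H\"older continuous of every order less than one (Theorem
\ref{nowhere}).

The double logarithm in \eqref{gamma} reflects a finite dimensional fact. Let
$\alpha(d,\Lambda)$ be the optimal H\"older exponent in De Giorgi's theorem in $\R^d$. It is
known that $\alpha(2,\Lambda)=\Lambda^{-1/2}$ \cite{PS}. We prove in Theorem \ref{exponent}
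that for each $\Lambda>1$
$$e^{-Cd}\le\alpha(d,\Lambda)\le Ce^{-cd},$$
where $c,C>0$ depend only on $\Lambda$.

Several of our tools are classical. The upper heat kernel bound follows Gross \cite{G} and
Davies and Simon \cite{DS}, as in \cite{BS1}. For Harnack's inequality we run De Giorgi's
iteration with a Faber--Krahn inequality, in the manner of Grigor'yan \cite{Gr}. For
polynomially decaying sides this part is close to \cite{BS1,BS2}, and the point here is the
sharp condition. For continuity we use Nash's entropy and overlap arguments. His lower
bound rests on a Poincar\'e inequality and loses too much in high dimension. We replace it
by a localized form of Borell's reverse hypercontractivity \cite{Bo}; global lower bounds
were obtained from negative exponents by Bakry \cite{Ba}. The counterexamples flatten a
boundary point at which Zaremba's cone condition holds, but which is irregular because of
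concentration of measure.

Section 2 contains the framework and the upper bound for the linear equation. Sections 3
and 4 prove Harnack's inequality and continuity. Section 5 shows that both conditions are
necessary and treats Gaussian measures. Section 6 concerns $\alpha(d,\Lambda)$, Section 7
the non-linear equation, and Section 8 gives examples.

\section{The Linear Equation}

\subsection{Framework}

Let $H=\ell^2$, with norm $|\cdot|$, and let $\pi_d$ be the projection onto the first $d$
coordinates. We consider two kinds of measures.

\medskip
\noindent(M1) $\mu$ is the product of the uniform probabilities on $[-a_k,a_k]$, where
$a_1\ge a_2\ge\dots>0$ and $\sum a_k^2<\infty$. Its support $K$ is compact, and the norm
topology on $K$ is the product topology.

\medskip
\noindent(M2) $\mu=\bigotimes_kN(0,\sigma_k^2)$, where $\sigma_k>0$ and
$\sum\sigma_k^2<\infty$. Here $K=H$.

\medskip
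Let $\cA(\Lambda)$ be the set of measurable maps $A$ from $K$ to the symmetric operators on
$H$ with $Id\le A\le\Lambda Id$. The form \eqref{form} is closable on smooth cylinder
functions. Its closure $(\cE,F)$ is a conservative strongly local Dirichlet form, regular
under (M1) and quasi-regular under (M2). Bounded Lipschitz functions belong to $F$, and the
product and chain rules hold (see \cite{FOT,MR}). We write $P_t$ for the semigroup and
$(X_t,P^x)$ for the diffusion. For $f=0$ the solution of \eqref{pde} is
$u_t=P_{T-t}\phi$.

For functions defined $\mu$-a.e., $\sup$, $\inf$ and $\osc$ are meant in the essential
sense. Open means open in $K$. Brownian motions have variance $2t$.

\begin{definition}
A \emph{cut-off} for an open set $U$ is a bounded Lipschitz function whose support has
positive distance from $K\setminus U$. A function $u$ is \emph{subharmonic} in $U$ if
$\eta u\in F$ and $\cE(u,\eta\varphi)\le0$ for all cut-offs $\eta\ge0$ and all
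$0\le\varphi\in F$. It is \emph{harmonic} if $u$ and $-u$ are subharmonic.

Under (M1), \emph{Harnack's inequality holds} if for every connected open $U$ and every
nonempty open $U'$ with $\overline{U'}\subset U$ there is $C$ such that
$\sup_{U'}u\le C\inf_{U'}u$ for all $u\ge0$ harmonic in $U$.
\end{definition}

\subsection{An upper bound for the semigroup}

Until the end of Section 4 we assume (M1) and $A\in\cA(\Lambda)$. For $s>0$ set
$$\beta_d(s)=\sum_{k>d}\log\lceil2a_k/s\rceil,\qquad\beta=\beta_0 .$$
As usual, $\Ent_\nu(g)=\int g\log g\,d\nu-\int g\,d\nu\,\log\int g\,d\nu$.

\begin{lemma}\label{lsi}
For $f\in F$, $s>0$ and $d\ge0$,
$$\Ent_\mu(f^2)\le s^2\|\nabla f\|_2^2+\beta(s)\|f\|_2^2,\qquad
\int_0^\infty\sqrt{\beta_d(s)}\,ds\le4R_d .$$
\end{lemma}

\begin{proof}
The uniform law on an interval of length $l$ is the image of $N(0,1)$ under a map with
Lipschitz constant $l/\sqrt{2\pi}$. By Gross's inequality it satisfies
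\begin{equation}\label{lsi1}
\Ent(f^2)\le\frac{l^2}\pi\int|f'|^2,
\end{equation}
and such inequalities pass to products \cite[Chapter 5]{BGL}. Cut $K$ into $e^{\beta(s)}$
congruent boxes with all sides at most $s$. The entropy of $f^2$ is the mean of its
entropies on the boxes plus the entropy of its box averages. The first term is at most
$s^2\|\nabla f\|_2^2$ and the second at most $\beta(s)\|f\|_2^2$.

Let $n(s)=\#\{k>d:a_k>s\}$. Since $\log\lceil x\rceil\le\#\{i\ge0:2^i<x\}$, we have
$\beta_d(s)\le\sum_{i\ge0}n(2^{i-1}s)$. Hence
$$\int_0^\infty\sqrt{\beta_d}\le4\int_0^\infty\sqrt n
=4\sum_{k\ge1}a_{d+k}(\sqrt k-\sqrt{k-1})\le4R_d. $$
\end{proof}

We shall use the following computation twice. Let $\nu=e^{-\Phi}\mu$ be a probability
measure with $\Phi$ Lipschitz. Let $u=P_tu_0$, with $u_0$ between two positive constants,
and let $p=p(t)$ be $C^1$. Put $\nu_t=u^p\nu/\int u^pd\nu$ and
$$\cH=\frac{\Ent_\nu(u^p)}{\int u^pd\nu},\qquad
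\cI=\int\langle A\nabla\log u,\nabla\log u\rangle\,d\nu_t .$$
Testing $\partial_tu=Lu$ with $u^{p-1}e^{-\Phi}$ gives, for $t>0$ and $p\neq0$,
\begin{equation}\label{der}
\frac d{dt}\Big(\frac1p\log\int u^pd\nu\Big)
=\frac{p'}{p^2}\cH+(1-p)\cI+\int\langle A\nabla\log u,\nabla\Phi\rangle\,d\nu_t .
\end{equation}
For a non-increasing function $b\ge0$ we write $\bar b(s)=\int_0^1b(sw^{1/4})\,dw$.

\begin{lemma}\label{ultra}
$\|P_{2s^2}\|_{L^1\to L^\infty}\le e^{\bar\beta(s)}$ for all $s>0$.
\end{lemma}

\begin{proof}
Take $\Phi=0$ and $\sigma(p)=s(2/p)^{1/4}$, and solve $p'=4(p-1)/\sigma(p)^2$, $p(0)=2$.
The solution reaches infinity at time
$\int_2^\infty\frac{\sigma(p)^2}{4(p-1)}dp\le s^2$. By Lemma \ref{lsi},
$\cH\le\sigma^2p^2\cI/4+\beta(\sigma)$, so \eqref{der} is at most
$p'\beta(\sigma(p))/p^2$. Integration gives
$\log\|P_{s^2}\|_{L^2\to L^\infty}\le\bar\beta(s)/2$, and the lemma follows by duality.
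\end{proof}

\section{Harnack's Inequality}

\begin{lemma}\label{fk}
Assume $R_0<\infty$. There is a non-increasing integrable function
$\Gamma:(0,\infty)\to(0,\infty)$ such that $\|f\|_2\le\Gamma(s)\|\nabla f\|_2$ whenever
$f\in F$ and $\mu(f\ne0)\le e^{-s}$.
\end{lemma}

\begin{proof}
Jensen's inequality gives $\Ent_\mu(f^2)\ge s\|f\|_2^2$. By Lemma \ref{lsi} we may therefore
take $\Gamma(s)=\sqrt{2/s}\,\inf\{\sigma:\beta(\sigma)\le s/2\}$. By Fubini's theorem,
$\int_0^\infty\Gamma=4\int_0^\infty\sqrt\beta\le16R_0$.
\end{proof}

\begin{theorem}\label{harnack}
Assume (M1) and $R_0<\infty$. For every $\Lambda$ and $A\in\cA(\Lambda)$, harmonic functions
are locally bounded and Harnack's inequality holds. The constant depends only on $(a_k)$,
$\Lambda$, $U$ and $U'$.
\end{theorem}

\begin{proof}
Fix $z\in U$. Put $Q_r=\{x\in K:\max_{k\le d}|x_k-z_k|<r\}$, and choose $d$ and $\rho$ with
$Q_{5\rho}\subset U$. By a chain argument it suffices to prove Harnack's inequality on
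$Q_\rho$. Constants in this proof may depend on $(a_k),\Lambda,z,d,\rho$.

Let $u$ be subharmonic in $Q_{4\rho}$ and $w=(u-k)^+$. Testing with $\eta^2w$ gives
$\cE(\eta w,\eta w)\le\Lambda\int w^2|\nabla\eta|^2d\mu$. Suppose that $r<r'\le3\rho$ and
$\mu(Q_{r'}\cap\{u>k\})\le e^{-s}$. Then Lemma \ref{fk} yields
\begin{equation}\label{step}
\|(u-k)^+\|_{L^2(Q_r)}\le\frac{\sqrt\Lambda\,\Gamma(s)}{r'-r}\,\|(u-k)^+\|_{L^2(Q_{r'})}.
\end{equation}

\textbf{Step 1.} We show that $\sup_{Q_\rho}u\le C\|u^+\|_{L^2(Q_{2\rho})}$ for such $u$.
Choose $n_0\ge1$ with $8\sqrt\Lambda\sum_{n\ge n_0}\Gamma(n)\le\rho$. Put $r_{n_0}=2\rho$,
$r_{n+1}=r_n-8\sqrt\Lambda\,\Gamma(n)$, $k_n=1-2^{-n}$ and
$y_n=\|(u-k_n)^+\|_{L^2(Q_{r_n})}$. If $y_n\le8^{-n}$, then
$$\mu(Q_{r_n}\cap\{u>k_{n+1}\})\le4\cdot16^{-n}\le e^{-n},$$
and \eqref{step} gives $y_{n+1}\le8^{-n-1}$. So $\|u^+\|_{L^2(Q_{2\rho})}\le8^{-n_0}$
implies $u\le1$ on $Q_\rho$. This proves the claim, and with it local boundedness.

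\textbf{Step 2.} Now let $u\ge0$ be harmonic in $U$. After adding a small constant, $u$ lies
between two positive constants on $\overline{Q_{4\rho}}$. Testing with $\varphi^2/u$ gives
$\int|\nabla\log u|^2\varphi^2d\mu\le4\Lambda\int|\nabla\varphi|^2d\mu$. Take
$\varphi=\eta g$, where $g=u^{p/2}$ and $\eta=\prod_{k\le d}(4\rho-|x_k-z_k|)^+$. Then
$$\int\eta^2|\nabla g|^2d\mu\le2\Lambda p^2\int(\eta^2|\nabla g|^2+g^2|\nabla\eta|^2)\,d\mu
\le Cp^2\int\eta^2(|\nabla g|^2+g^2)\,d\mu .$$
In the last step we used Hardy's inequality
$\int_Ig^2\le C\int_I\mathrm{dist}(\cdot,\partial I)^2(g'^2+g^2)$ in each of the first $d$
variables.

Let $\nu$ be the normalization of $\eta^2\mu$. It is a product of log-concave measures on
intervals of bounded length, so it satisfies a Poincar\'e inequality. Multiply $u$ by a
constant so that $1$ is a $\nu$-median of $u$. For small $|p|$ we obtain
$\|g-1\|_{L^2(\nu)}\le C|p|\,\|g\|_{L^2(\nu)}$, and hence $\|g\|_{L^2(\nu)}\le2$. So there
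is $p>0$, independent of $u$ and $A$, with
\begin{equation}\label{cross}
\int_{Q_{3\rho}}(u^p+u^{-p})\,d\mu\le C .
\end{equation}
Since $u^{-p/2}$ is subharmonic, Step 1 gives $\inf_{Q_\rho}u\ge1/C$.

\textbf{Step 3.} By \eqref{cross} there is $n_1$ such that
$\mu(Q_{3\rho}\cap\{u>2^n\})\le e^{-pn/2}$ for $n\ge n_1$, and
$4\sqrt\Lambda\sum_{n\ge n_1}\Gamma(pn/2)\le\rho$. Put $r_{n_1}=2\rho$ and
$r_{n+1}=r_n+4\sqrt\Lambda\,\Gamma(pn/2)$. If $\|u\|_{L^2(Q_{r_n})}\ge2^{n+1}$, then
$\|(u-2^n)^+\|_{L^2(Q_{r_n})}\ge2^n$, and \eqref{step} gives
$\|u\|_{L^2(Q_{r_{n+1}})}\ge2^{n+2}$. This cannot go on forever, because
$u\in L^2(Q_{3\rho})$. Therefore $\|u\|_{L^2(Q_{2\rho})}<2^{n_1+1}$, and Step 1 gives
$\sup_{Q_\rho}u\le C$.
\end{proof}

\section{Continuity of the Solutions}

In this section $C$ denotes constants that depend only on $\Lambda$.

\subsection{Estimates at a single scale}

Fix $d\ge1$, $z\in K$ and $r$ with
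\begin{equation}\label{scale}
R_d\le r\le a_d .
\end{equation}
At such a scale $K$ behaves like a space of dimension $d$. Put
$$\psi(x)=|\pi_d(x-z)|,\qquad D(\rho)=\{\psi<\sqrt d\,\rho\},\qquad
V=\sum_{k\le d}\log(a_k/r).$$
For $s\le r$ we have $\beta(s)\le V+b(s)$, where $b(s)=d\log(3r/s)+\beta_d(s)$. By Lemma
\ref{lsi} and \eqref{scale}, $\int_0^r\sqrt b\le6\sqrt d\,r$. Also
$\bar b(s)\le\sum_{i\ge0}16^{-i}b(2^{-i-1}s)$, so that
$\int_0^r\sqrt{\bar b}\le4\int_0^r\sqrt b$. With Lemma \ref{ultra} we obtain
\begin{equation}\label{upper}
\|P_{2s^2}\|_{L^1\to L^\infty}\le e^{V+\bar b(s)}\quad(s\le r),\qquad
\int_0^r\sqrt{\bar b}\le24\sqrt d\,r,\qquad\bar b(r)\le24^2d .
\end{equation}

\begin{lemma}\label{moment}
$P_t\psi\le2\psi+C\sqrt d\,r$ a.e., for all $t\le8r^2$.
\end{lemma}

\begin{proof}
Let $u_0$ be a probability density between two positive constants. Put $u_t=P_tu_0$,
$$m(t)=\int\psi u_t\,d\mu,\qquad m^*=\max_{t\le8r^2}m(t),\qquad S(t)=\int u_t\log u_t\,d\mu .$$
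By the Cauchy--Schwarz inequality, $|m'|=|\cE(u_t,\psi)|\le\sqrt{-\Lambda S'}$. Since
$\sqrt d\,\psi\ge\sum_{k\le d}|x_k-z_k|$, we have $\int e^{-\sqrt d\psi/r}d\mu\le e^{-V}$.
The entropy inequality therefore gives $S(t)\ge V-\sqrt d\,m^*/r$ for $t\le8r^2$.

Let $t_i=8\cdot4^{-i}r^2$. By \eqref{upper}, $S(t_{i+1})\le V+\bar b(2^{-i}r)$. Hence
\begin{align*}
m^*-m(0)&\le\sum_{i\ge0}\sqrt{\Lambda t_i\,(S(t_{i+1})-S(t_i))}\\
&\le C\sum_{i\ge0}2^{-i}r\big(\bar b(2^{-i}r)+\sqrt d\,m^*/r\big)^{1/2}
\le C\sqrt d\,r+C(\sqrt d\,r\,m^*)^{1/2}.
\end{align*}
Thus $m^*\le2m(0)+C\sqrt d\,r$. As $P_t$ is symmetric and $u_0$ is arbitrary, the lemma
follows.
\end{proof}

Let $\nu=Z^{-1}e^{-\psi^2/2r^2}\mu$, where $Z$ is the normalizing constant. This is a
product measure. Computing one factor at a time, we find
\begin{equation}\label{Z}
e^{-V-Cd}\le Z\le e^{-V+Cd},\qquad\int e^{\psi^2/4r^2}d\nu\le2^{d/2}.
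\end{equation}
Moreover $\Ent_\nu(f^2)\le2r^2\int|\nabla f|^2d\nu$. For the first $d$ factors this is the
Bakry--\'Emery inequality on an interval. For the others it follows from \eqref{lsi1},
because $a_{d+1}\le R_d\le r$.

\begin{lemma}\label{reverse}
Let $p_0=1/(4\sqrt\Lambda)$. For Borel sets $E_1,E_2\subset K$,
$$\int_{E_2}P_{r^2}1_{E_1}\,d\nu\ge e^{-2\Lambda d}\,\nu(E_1)^{1/p_0}\,\nu(E_2)^{1+1/p_0}.$$
\end{lemma}

\begin{proof}
We use \eqref{der} with $u_0=1_{E_1}+\varepsilon$ and $p(t)=p_0(1-2t/r^2)$, $0\le t\le r^2$.
The logarithmic Sobolev inequality for $\nu$ gives $\cH\le r^2p^2\cI/2$. The entropy
inequality and \eqref{Z} give $\int\psi^2d\nu_t\le4r^2(\cH+d/2)$. Since
$|\nabla\Phi|=\psi/r^2$,
$$\int\langle A\nabla\log u,\nabla\Phi\rangle d\nu_t
\ge-\frac{\cI}4-\frac\Lambda{r^4}\int\psi^2d\nu_t
\ge-\frac{\cI}4-2\Lambda p_0^2\,\cI-\frac{2\Lambda d}{r^2}.$$
So \eqref{der} is at least
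$$\Big(\frac34-2p_0-2\Lambda p_0^2\Big)\cI-\frac{2\Lambda d}{r^2}\ge-\frac{2\Lambda d}{r^2}.$$
The differentiated quantity extends continuously across $p=0$, with value
$\int\log u\,d\nu$. For $u=P_{r^2}u_0$ we conclude that
$$\Big(\int u^{-p_0}d\nu\Big)^{-1/p_0}\ge e^{-2\Lambda d}\,\nu(E_1)^{1/p_0}.$$
By Jensen's inequality on $E_2$, the left side is at most
$\nu(E_2)^{-1-1/p_0}\int_{E_2}u\,d\nu$. Let $\varepsilon\to0$.
\end{proof}

\begin{proposition}\label{lower}
There is $C_0=C_0(\Lambda)\ge1$ such that the following holds under \eqref{scale}, with
$\theta=e^{-C_0d}$. For every bounded $g$,
\begin{equation}\label{osc1}
\osc_{D(r)}P_{5r^2}g\le(1-\theta)\osc_Kg .
\end{equation}
If $0\le g\le1$ and $N\ge1$, then
\begin{equation}\label{osc2}
\osc_{D(r)}P_{5r^2}g\le(1-\theta)\osc_{D(Nr)}g+C/N .
\end{equation}
\end{proposition}

\begin{proof}
Let $f_1,f_2$ be bounded probability densities vanishing outside $D(r)$, and put
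$g_i=P_{2r^2}f_i$. By \eqref{upper}, $g_i\le e^{V+Cd}$. By Lemma \ref{moment} there is
$C_1=C_1(\Lambda)$ such that $g_i$ has mass at least $1/2$ on $D'=D(C_1r)$. By \eqref{Z},
$e^{V-Cd}\le d\nu/d\mu\le e^{V+Cd}$ on $D'$. In particular $\mu(D')\le e^{-V+Cd}$.

The set $E_i=D'\cap\{g_i\ge1/(4\mu(D'))\}$ carries at least $1/4$ of the mass of $g_i$.
Hence $\mu(E_i)\ge e^{-V-Cd}$ and $\nu(E_i)\ge e^{-Cd}$. Lemma \ref{reverse} now gives
\begin{align*}
\int f_2P_{5r^2}f_1\,d\mu=\int g_2P_{r^2}g_1\,d\mu
&\ge e^{2V-Cd}\int_{E_2}P_{r^2}1_{E_1}\,d\mu\\
&\ge e^{V-Cd}\int_{E_2}P_{r^2}1_{E_1}\,d\nu\ge e^{V-Cd},
\end{align*}
where $C$ increases from step to step. Since $\mu(D(r))\ge2^{-d}e^{-V}$, there is $C_0$ such
that
$$P_{5r^2}g\ge\frac{\theta}{\mu(D(r))}\int_{D(r)}g\,d\mu\quad\text{a.e. on }D(r),
\qquad\text{for all }g\ge0 .$$
Applying this to $g-\inf g$ and to $\sup g-g$ gives \eqref{osc1}.

For \eqref{osc2}, truncate $g$ at its infimum and supremum over $D(Nr)$. By Lemma
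\ref{moment} this changes $P_{5r^2}g$ by at most $C/N$ on $D(r)$. Then apply \eqref{osc1}.
\end{proof}

\subsection{The continuity theorem}

\begin{theorem}\label{cont}
Assume (M1), $\gamma>C_0(\Lambda)$ and $A\in\cA(\Lambda)$. Then for each $t>0$ the operator
$P_t$ has a kernel which is continuous on $K\times K$, and $(P_t)$ is a Feller semigroup.
Every harmonic function has a continuous version.
\end{theorem}

\begin{proof}
Since $\gamma>0$, all $R_d$ are finite. Fix $C_0<\gamma'<\gamma$. We claim that
\begin{equation}\label{gap}
\log(a_d/R_d)\ge e^{\gamma'd}\quad\text{for infinitely many }d .
\end{equation}
Otherwise the inequality $R_{d-1}\le a_d+R_d$ gives $\log(R_{d-1}/R_d)\le2e^{\gamma'd}$ for
large $d$, and summation yields $\gamma\le\gamma'$.

Let $t>0$, $z\in K$ and $0\le g\le1$. Take $d$ as in \eqref{gap} with $5a_d^2\le t$. Put
$N=\theta^{-2}$, $r_i=N^iR_d$ and $n=\lfloor e^{\gamma'd}/(2C_0d)\rfloor$. Then
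$r_0,\dots,r_n$ satisfy \eqref{scale}, and $\sum_{i<n}5r_i^2\le t$. So we may write
$$P_tg=P_{5r_0^2}\cdots P_{5r_{n-1}^2}\,\tilde g,\qquad0\le\tilde g\le1 .$$
Applying \eqref{osc2} $n$ times, we obtain
$$\osc_{D(r_0)}P_tg\le e^{-n\theta}+C\theta .$$
The right side tends to zero along \eqref{gap}, and $D(r_0)$ is a neighbourhood of $z$. Hence
the functions $P_tg$, $0\le g\le1$, have equicontinuous versions.

By \eqref{upper}, these versions are given by bounded densities $p_t(x,\cdot)$.
Equicontinuity means that $x\mapsto p_t(x,\cdot)$ is continuous in $L^1$, hence in $L^2$.
So $\int p_t(x,\cdot)p_t(y,\cdot)\,d\mu$ is a continuous kernel for $P_{2t}$.

Lemma \ref{moment} now holds at every point. Evaluated at $z$, it says that under
\eqref{scale}
\begin{equation}\label{disp}
\int|\pi_d(y-z)|\,p_t(z,y)\,\mu(dy)\le C\sqrt d\,r\qquad(z\in K,\ t\le8r^2).
\end{equation}
Since $\sqrt d\,a_d\to0$ and $\sum_{k>d}a_k^2\to0$, the semigroup is strongly continuous on
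$C(K)$. From now on $X$ is the corresponding Feller diffusion, defined from every point.

Finally, let $g\in F$ with $0\le g\le1$ be harmonic in an open set $U$, and let $\tau_U$ be
the exit time. The quasi-continuous version satisfies $g(x)=E^xg(X_{t\wedge\tau_U})$ for a.e.\
$x$ (see \cite[Section 5.4]{FOT}). Hence
\begin{equation}\label{harm}
|g(x)-P_tg(x)|\le P^x(\tau_U\le t)\quad\text{for a.e. }x\in U .
\end{equation}
For a Feller process the right side tends to zero as $t\to0$, uniformly on compact subsets of
$U$. So $g$ has a continuous version on $U$. By Theorem \ref{harnack}, every harmonic
function agrees locally with an affine function of such a $g$.
\end{proof}

\section{Discontinuous Solutions}

In this section $\mu$ satisfies (M1) or (M2). Fix $\Lambda>1$ and put
$\kappa=\Lambda^{1/6}-1$. Write $x=(x_1,x')$, and let $\mu'$ and $K'$ be the law and the range
of $x'$. Let $Y=(Y^k)_{k\ge2}$ be the diffusion on $K'$ with identity coefficient. Its
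coordinates evolve independently. Under (M1) they are reflecting Brownian motions, which we
realize as $1$-Lipschitz foldings of free ones. Under (M2) they are Ornstein--Uhlenbeck
processes. Let $W$ be a real Brownian motion from $0$, independent of $Y$ and of the initial
data.

\subsection{Shears}

For a Borel field $v=(v_k)_{k\ge2}$ on $K$ with $|v|\le\kappa$, define $A_v$ by
\begin{equation}\label{Av}
\langle A_v\xi,\xi\rangle=\varrho^{-2}\xi_1^2+|\xi'+\varrho^{-1}\xi_1v|^2 .
\end{equation}
Here $\varrho=1$ under (M1), and $\varrho=\max\{e^{-x_1^2/2\sigma_1^2},(1+\kappa)^{-1}\}$ under
(M2). Then $(1+\kappa)^2A_v\in\cA(\Lambda)$. The constant factor only rescales time, so we work
with $A_v$.

Under (M2) we take $\int_0^{x_1}\varrho$ as the new first coordinate and still call it $x_1$.
In both cases \eqref{Av} then holds with $\varrho=1$, and $x_1$ has constant density on an
interval $(-\ell_0,\ell_0)$. Under (M1), $\ell_0=a_1$.

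For $\ell<\ell_0$ let $\Sigma_\ell=\{|x_1|<\ell\}$. Let $h_\ell$ minimize $\cE$ among the
functions in $F$ that equal $\sgn x_1$ outside $\Sigma_\ell$. It is harmonic in
$\Sigma_\ell$, and $h_\ell(x)=E^x\sgn X^1_{\tau_{\Sigma_\ell}}$ a.e.

\begin{lemma}\label{shear}
(i) Let $\Delta\subset(-\ell_0,\ell_0)$ be an open interval, $O\subset K'$ open, and $\Psi$
Lipschitz on $K'$, with $v=\nabla\Psi$ a.e.\ on $\Delta\times O$. Under (M2) let $v,O,\Psi$
depend on finitely many coordinates. Start $X$ from a law with bounded $\mu$-density. Up to
the exit time from $\Delta\times O$, it has the law of
\begin{equation}\label{model}
\big(X_0^1+W_t+\Psi(Y_t)-\Psi(Y_0),\ Y_t\big),\qquad Y_0=X_0' .
\end{equation}
(ii) If $|v_n|\le\kappa$ and $v_n\to v$ a.e., then the corresponding functions $h_\ell$ and
$P_tg$, $g\in L^2$, converge in $L^2(\mu)$.
\end{lemma}

\begin{proof}
(i) The map $T(y,x')=(y+\Psi(x'),x')$ is bi-Lipschitz and preserves $dy\otimes\mu'$. For
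Lipschitz $u$ supported in $\Delta\times O$, the chain rule gives
$|\nabla(u\circ T)|^2=\langle A_v\nabla u,\nabla u\rangle\circ T$. So $T$ identifies the part
of $\cE$ on $\Delta\times O$ with the part of the form of $(W,Y)$ on
$T^{-1}(\Delta\times O)$. These parts are the forms of the killed processes
\cite[Section 4.4]{FOT}. The exit positions correspond by continuity of the paths.

(ii) Let $h_n$ and $\cE_n$ belong to $v_n$, and put $h=h_\ell$. Then
$$\cE_n(h_n-h,h_n-h)=\int\langle(A_v-A_{v_n})\nabla h,\nabla(h_n-h)\rangle\,d\mu .$$
Ellipticity and dominated convergence give $\nabla h_n\to\nabla h$ in $L^2$. The Poincar\'e
inequality in $x_1$ gives $h_n\to h$. The same argument shows that the resolvents converge
strongly, and hence so do the semigroups.
\end{proof}

\subsection{Blocks of coordinates}

By \eqref{model}, a group of coordinates which relaxes to equilibrium can push $X^1$. We use
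groups that relax on different time scales. For a finite set $I_j\subset\{2,3,\dots\}$ write
$x^{(j)}=(x_k)_{k\in I_j}$.

\begin{lemma}\label{blocks}
There are a universal constant $M_0\ge4$, a set $J\subset\{1,2,\dots\}$, and disjoint finite
sets $I_j$, $j\in J$, with the following data depending only on $x^{(j)}$: a $1$-Lipschitz
function $\phi_j$ with values in $[0,\delta_j]$, where $\delta_j>0$; open sets
$U_j\subset\{\phi_j=0\}$ and $G_j\subset\{\phi_j=\delta_j\}$; and a set $Z_j$ of positive
measure. With $s_j=4^{-j}/M_0$, $t_j=M_04^{-j}$ and suitable numbers $\eta_j$, they satisfy:
\begin{itemize}
\item[(B1)] If $Y^{(j)}$ starts in equilibrium, then with probability at least $1-\eta_j$ it
stays in $G_j$ during $[0,1]$.
\item[(B2)] If $Y^{(j)}$ starts at any point of $Z_j$, then with probability at least
$1-\eta_j$ it stays in $U_j$ during $[0,s_j]$ and in $G_j$ during $[t_j,1]$.
\item[(B3)] $\sum\eta_j\le1/8$, $\sum\delta_j^2<\infty$ and
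$\sum\sup_{Z_j}|x^{(j)}|^2<\infty$.
\item[(B4)] Under (M2), $\sum\delta_j=\infty$. Under (M1), with
$d(j)=\#\{k:a_k>2^{-j}\}$, we have for all large integers $j$
$$R_{d(j)}\le32\sum_{i\in J,\,i\ge j}\delta_i+2^{-j/2}.$$
\end{itemize}
\end{lemma}

\begin{proof}
It suffices to obtain $\sum\eta_j<\infty$, since we may discard finitely many $j$.

\emph{Case (M1).} Let $I_j=\{k\ge2:2^{-j-1}<a_k\le2^{-j}\}$, $n_j=\#I_j$ and
$J=\{j\ge1:n_j\ge j^2\}$. Put $\delta_j=2^{-j}\sqrt{n_j}/16$ and
\begin{gather*}
\phi_j=(|x^{(j)}|-\delta_j)^+\wedge\delta_j,\qquad U_j=\{|x^{(j)}|<\delta_j\},\qquad
G_j=\{|x^{(j)}|>2\delta_j\},\\
Z_j=\{|x_k|\le2^{-j}/M_0\text{ for all }k\in I_j\}.
\end{gather*}
Rescale space by $2^j$ and time by $4^j$. Each coordinate of the block becomes a reflecting
Brownian motion $y$ on an interval $[-\alpha,\alpha]$ with $1/2<\alpha\le1$. Its second moment
in equilibrium exceeds $1/12$. So, for a large universal $M_0$,
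$$E\min_{[s,s+1/M_0]}y^2\ge\frac1{16}$$
if $y$ starts in equilibrium, and also for any starting point if $s\ge M_0$. We can further
arrange that $E\max_{[0,1/M_0]}y^2\le1/512$ if $|y_0|\le1/M_0$.

These minima and maxima lie in $[0,1]$ and are independent for different coordinates. In the
rescaled variables, $G_j=\{\sum y_k^2>n_j/64\}$ and $U_j=\{\sum y_k^2<n_j/256\}$. Hoeffding's
inequality and a union bound over time intervals give (B1) and (B2), with
$\eta_j\le C4^je^{-cj^2}$.

The last two sums in (B3) are at most $C\sum a_k^2$. Block $i\ge j$ contributes at most
$2\cdot2^{-i}\sqrt{n_i}$ to $R_{d(j)}$. This equals $32\delta_i$ if $i\in J$, and is at most
$2i2^{-i}$ for large $i\notin J$. This proves (B4).

\emph{Case (M2).} Let $J$ be the infinite set of $j\ge1$ for which some $k\ge2$ satisfies
$2^{-j-1}<\sigma_k\le2^{-j}$, and let $I_j$ consist of one such $k$. Divide $J$ into
consecutive groups $J^g$, $g\ge1$, of $\lceil4^g/g^2\rceil$ elements. Put $\delta_j=2^{-g}$
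for $j\in J^g$. Then $\sum\delta_j^2<\infty$, $\sum\delta_j=\infty$ and $\delta_j\ge1/(4j)$.

Fix a smooth $1$-Lipschitz function $\chi:\R\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$
on $[3,\infty)$. Put
$$\phi_j=\delta_j\chi(x_k/\delta_j),\quad U_j=\{x_k>3\delta_j\},\quad G_j=\{x_k<\delta_j\},\quad
Z_j=\{4\delta_j\le x_k\le5\delta_j\}.$$
We have $Y^k_t=e^{-t/\sigma_k^2}Y_0^k+\sigma_k\xi_{t/\sigma_k^2}$, where $\xi$ is a standard
Ornstein--Uhlenbeck process from $0$. Outside an event of probability $C4^je^{-c4^j/j^2}$, the
second term has modulus at most $\delta_j/4$ for all $t\le1$. The same bound holds for $Y_0^k$
in equilibrium. This gives (B1) and (B2) for any $M_0\ge32$.
\end{proof}

Call a block \emph{loaded} if it starts in $Z_j$, and \emph{at rest} if it starts in
equilibrium. Unless stated otherwise, a loaded block starts from its equilibrium law
conditioned on $Z_j$, and different blocks start independently. Call a block \emph{regular}
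if it behaves as in (B2) or (B1), respectively.

Fix a universal integer $m$ with $4^m\ge M_0^2$. Then $t_i\le s_j$ whenever $i\ge j+m$. Below,
all block indices range over $J$. Consider the open sets
$$O_{j_1,n}=\bigcap_{j_1\le j,\ j+m\le i\le n}(U_j\cup G_j\cup G_i).$$
If all blocks $j\ge j_1$ are regular, then $Y_t\in O_{j_1,n}$ for all $t\le1$. Indeed,
$Y_t\notin U_j\cup G_j$ forces $t>s_j\ge t_i$, and so $Y_t\in G_i$.

For a bounded sequence $(\epsilon_j)$ and $n\le\infty$ put
\begin{equation}\label{wn}
w_n=\sum_{j\le n}\epsilon_j\nabla\phi_j\prod_{j+m\le i\le n}1_{G_i}.
\end{equation}
The terms are orthogonal, and at most $m$ of them are nonzero at any point. Hence
$|w_n|\le\sqrt m\sup|\epsilon_j|$. By (B1) and the Borel--Cantelli lemma, almost every point
lies in $G_i$ for all large $i$. Therefore
\begin{equation}\label{wprop}
w_n\to w_\infty\ \text{a.e.},\qquad
w_n=\nabla\sum_{j\le n}\epsilon_j\phi_j\ \text{ on }O_{1,n}.
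\end{equation}

\subsection{Gaussian measures and large cubes}

\begin{theorem}\label{nowhere}
Assume (M2), or (M1) with $R_0=\infty$. For every $\Lambda>1$ there is $A\in\cA(\Lambda)$ with
the following properties.
\begin{itemize}
\item[(i)] For every small $t>0$ there is a bounded smooth function $g$ of $x_1$ such that
$P_tg$ has no continuous version.
\item[(ii)] There is a harmonic function in a slab which has supremum $1$ and infimum $-1$ on
every nonempty open subset of the slab.
\end{itemize}
Under (M2), property (i) also holds for some $A\in\cA(\Lambda)$ which is H\"older continuous
in operator norm, of every order less than one.
\end{theorem}

\begin{proof}
By (B4), $\sum\delta_j=\infty$, and Steps 1 and 2 use only this. Choose
$\epsilon_j=\pm\kappa/\sqrt m$ so that both the positive and the negative part of
$\sum\epsilon_j\delta_j$ diverge. Take $v=w_\infty$ and fix $\ell<\ell_0$. Each estimate below
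is proved for $v=w_n$, uniformly in large $n$, and passes to $w_\infty$ by Lemma
\ref{shear}(ii).

\textbf{Step 1: property (i).} Let $|g|\le1$, with $g=\sgn x_1$ for $|x_1|\ge\ell/4$. Let
$t\le1$ satisfy $P(\max_{[0,t]}|W|\ge\ell/8)\le1/8$. For each sign and each large $q$, choose a
finite set $J'\subset[q,\infty)$ of indices at which $\epsilon_j$ has that sign, with
$$\ell/2\le\sum_{j\in J'}|\epsilon_j|\delta_j\le5\ell/8 .$$
Define the initial law $\nu_q^\pm$ as follows: $x_1$ is uniform on $(-\ell/8,\ell/8)$, the
blocks in $J'$ are loaded, and all other coordinates are in equilibrium.

With probability at least $3/4$, all blocks are regular and $\max_{[0,t]}|W|<\ell/8$. On this
event, by \eqref{wprop} and Lemma \ref{shear}(i), the first coordinate is
$$X_s^1=X_0^1+W_s+\sum_{j\in J'}\epsilon_j\phi_j(Y_s),\qquad s\le t .$$
It stays in $(-\ell,\ell)$, and $\pm X^1_t\ge\ell/4$ as soon as $t_q\le t$. Hence
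$\pm\int P_tg\,d\nu_q^\pm\ge1/2$. By (B3), $\nu_q^+$ and $\nu_q^-$ have the same weak limit as
$q\to\infty$. So $P_tg$ has no continuous version.

\textbf{Step 2: property (ii).} Let $B\subset\Sigma_\ell$ be the ball in $K$ with centre $z$
and radius $4\rho$, and let $\varepsilon>0$. Make the following choices, in this order.
\begin{itemize}
\item Choose $d$ with $|z-\pi_dz|<\rho$ and $\mu(|x-\pi_dx|\ge\rho)<\varepsilon$.
\item Choose $j_1$ so that the blocks $j\ge j_1$ avoid the first $d$ coordinates,
$\sum_{j\ge j_1}\eta_j<\varepsilon$, and $\sum_{j\ge j_1}\sup_{Z_j}|x^{(j)}|^2<\rho^2$.
\item Choose $j_2\in J$ with $j_2\ge j_1+m$ and
$P(\max_{[0,s_{j_2}]}|W|\ge\rho)<\varepsilon$.
\item Choose a finite set $J'\subset[j_2+m,\infty)$ on which $\epsilon_j>0$, with
$\sum_{J'}\epsilon_j\delta_j>3\ell$.
\end{itemize}
Let $\nu$ be $\mu$ conditioned on $|\pi_d(x-z)|<\rho$ and on $Z_j$ for all
$j\in J'\cup\{j_2\}$. Then $\nu(B)\ge1-\varepsilon$.

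On $O=U_{j_2}\cap O_{j_1,n}$ the terms of \eqref{wn} with $j<j_1$ vanish, because they contain
the factor $1_{G_{j_2}}$. So $w_n=\nabla\sum_{j_1\le j\le n}\epsilon_j\phi_j$ on $O$. With
probability at least $1-2\varepsilon$, the blocks $j\ge j_1$ are regular and $|W|<\rho$ on
$[0,s_{j_2}]$. Then $Y$ stays in $O$ during $[0,s_{j_2}]$. Moreover, the term
$\Psi(Y_t)-\Psi(Y_0)$ in \eqref{model} equals $\sum_{J'}\epsilon_j\phi_j(Y_t)$. It is
nonnegative and exceeds $3\ell$ at time $s_{j_2}$. So the process leaves the slab through
$\{x_1=\ell\}$.

Hence $\int h_\ell\,d\nu\ge1-4\varepsilon$. As $\varepsilon$ is arbitrary, $\sup_Bh_\ell=1$.
Using negative $\epsilon_j$ instead gives $\inf_Bh_\ell=-1$.

\textbf{Step 3: H\"older coefficients.} Assume (M2). Let $\Pi$ be the metric projection onto
the ball of radius $\sqrt m$. Put $e_g=c(-1)^gg^22^{-g}$, with $c>0$ so small that
$\sqrt m\sum|e_g|\le\kappa$. Replace \eqref{wn} by
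$$w_n=\sum_ge_g\,\Pi\Big(\sum_{j\in J^g,\,j\le n}\nabla\phi_j\Big).$$
On $O_{1,n}$ at most $m$ of the gradients are nonzero, so \eqref{wprop} holds with
$\epsilon_j=e_g$ for $j\in J^g$. For large $g$ we have
$\sum_{J^g}|\epsilon_j|\delta_j\ge c$. Hence Step 1 applies unchanged.

The inner sum is $C2^g$-Lipschitz on $H$, because its derivative is diagonal. So, for
$0<\vartheta<1$,
$$|w_\infty(x)-w_\infty(y)|\le C\sum_gg^22^{-g}\min\{1,2^g|x-y|\}\le C_\vartheta|x-y|^\vartheta .$$
Since $\varrho^{-1}$ is bounded and Lipschitz, $A_{w_\infty}$ has the same regularity.
\end{proof}

\subsection{Small cubes}

The last construction also uses the radial field. In high dimension the radius grows so fast
that a single Brownian coordinate is unlikely to catch up with it.

\begin{lemma}\label{radial}
There are constants $C_\kappa$ and $c_\kappa>0$, with $c_\kappa\to\infty$ as
$\kappa\to\infty$, such that the following holds. Let $y=(y^1,\dots,y^n)$ consist of
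independent reflecting Brownian motions on intervals $[-\alpha_k,\alpha_k]$ with
$\alpha_k\ge2^{-m}$, started anywhere. Then
$$P\Big(\frac\kappa2|y_t|\le|W_t|+1\text{ for some }t\in[1/4,1]\Big)\le C_\kappa e^{-c_\kappa n}.$$
\end{lemma}

\begin{proof}
Let $0<\lambda\le1$, $s\ge1/4$ and $\zeta_k=\min_{[s,s+\lambda^2]}|y^k|$. Then
$\zeta_k\ge|y^k_s|-\omega_k$, where $\omega_k$ is the maximal displacement of the unfolded
motion during this time interval. It is independent of $y_s^k$, and $E\omega_k\le C\lambda$.
The density of $y_s^k$ is bounded by a universal constant. Therefore
$Ee^{-\zeta_k^2/\lambda^2}\le C_2\lambda$ for a universal $C_2\ge1$. Chebyshev's inequality
and a union bound give
$$P\Big(\min_{[1/4,1]}|y|\le\lambda\sqrt n\Big)\le2\lambda^{-2}(eC_2\lambda)^n .$$
On the other hand,
$P(\max_{[0,1]}|W|+1\ge\kappa\lambda\sqrt n/2)\le Ce^{-\kappa^2\lambda^2n/32}$. Take
$\lambda=\min\{\kappa^{-1/2},(e^2C_2)^{-1}\}$.
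\end{proof}

Put $c_0(\Lambda)=c_\kappa$. It is positive for $\Lambda>1$ and tends to infinity with
$\Lambda$.

\begin{theorem}\label{point}
Assume (M1), $\Lambda>1$ and $\gamma<c_0(\Lambda)$. Then there is $A\in\cA(\Lambda)$ which has
property (i) of Theorem \ref{nowhere}, and for which some bounded harmonic function in a slab
has no continuous version.
\end{theorem}

\begin{proof}
If $\sum\delta_j=\infty$, the proof of Theorem \ref{nowhere} applies. So let
$\sum\delta_j<\infty$. Take $\epsilon_j=\epsilon=\kappa/(2\sqrt m)$ in \eqref{wn}, and put
$$v_n=\sgn(x_1)\Big(\frac\kappa2\frac{x'}{|x'|}+w_n\Big),\qquad
\Psi(x')=\frac\kappa2|x'|+\epsilon\sum_j\phi_j .$$
The function $\Psi$ is continuous and nonnegative, and $\Psi(0)=0$. We use $v=v_\infty$. The
form is invariant under $x_1\mapsto-x_1$.

For large $q$ define an initial law $\nu_q$ as follows. The coordinates $k\ge2$ are
independent. Those with $a_k>2^{-q}$ are uniform on $[-2^{-q}/M_0,2^{-q}/M_0]$, and the others
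are in equilibrium. Finally $x_1=y+\Psi(x')$, where $y$ is independent and uniform on
$(0,1/q)$. Then $\nu_q$ has a bounded density, and its support shrinks to $0$ as $q\to\infty$.
The blocks $j<q$ are loaded and the others are at rest.

We claim that there is $t_*\in(0,1]$ with the following property. For all large $q$, with
probability at least $3/4$, all blocks are regular and
\begin{equation}\label{claim}
\sqrt t\le W_t+\Psi(Y_t)\le a_1/2\qquad\text{for }0\le t\le t_* .
\end{equation}

Fix $\gamma<\gamma'<c_\kappa$. Consider the lower bound for $t\in[4^{-j-1},4^{-j}]$, where $j$
is any large integer. At these times all regular blocks $i\ge j+m$ are in $G_i$. There are two
cases.

\emph{Case 1: $\sum_{i\ge j+m}\delta_i\ge2^{-j/2}$.} If the blocks are regular, then
$\Psi(Y_t)\ge\epsilon2^{-j/2}$. The lower bound can then fail only if
$2^j\max_{[0,4^{-j}]}|W|\ge\epsilon2^{j/2}-1$. These probabilities are summable in $j$.

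\emph{Case 2: $\sum_{i\ge j+m}\delta_i<2^{-j/2}$.} Let $d=d(j+m)$. By (B4),
$R_d\le33\cdot2^{-j/2}$. Since $d\to\infty$ as $j\to\infty$, the definition of $\gamma$ gives
$$e^{\gamma'd}\ge\log(1/R_d)\ge j/4 .$$
Apply Lemma \ref{radial} to the coordinates $2,\dots,d$, with space rescaled by $2^j$ and time
by $4^j$. The lower bound fails with probability at most
$C_\kappa e^{-c_\kappa(d-1)}\le Cj^{-c_\kappa/\gamma'}$, which is again summable.

Neither estimate depends on $q$. So for small $t_*$ the lower bound in \eqref{claim} costs at
most $1/16$ in probability. The same is true for the upper bound when $q$ is large. Indeed,
$\Psi$ is continuous, and $\max_{t\le t_*}|Y_t-Y_0|\to0$ in probability as $t_*\to0$,
uniformly in the starting point. Irregular blocks cost at most $1/8$. This proves the claim.

Now let $n\ge q$, and apply Lemma \ref{shear}(i) to $v_n$ on $(0,a_1)\times O_{1,n}$. On the
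event of the claim, the first coordinate of \eqref{model} is $y+W_t+\Psi(Y_t)$. For $t\le t_*$
it stays in $(0,a_1)$ and exceeds $\sqrt t$.

Let $\ell=\sqrt{t_*}$ and $0<t\le t_*$. Let $g(x_1)$ be smooth and odd, with $|g|\le1$ and
$g=1$ on $[\sqrt t,\infty)$. We obtain
$$\int h_\ell\,d\nu_q\ge\frac12,\qquad\int P_tg\,d\nu_q\ge\frac12,$$
first for $v_n$ and then, by Lemma \ref{shear}(ii), for $v$. Both functions are odd in $x_1$.
So both have oscillation at least $1$ on every neighbourhood of $0$.
\end{proof}

We can now state the two criteria.

\begin{theorem}\label{main}
Assume (M1), and let $\cA=\bigcup_\Lambda\cA(\Lambda)$.
\begin{itemize}
\item[(a)] Harnack's inequality holds for all $A\in\cA$ if and only if
$\sum_ka_k/\sqrt k<\infty$.
\item[(b)] Each of the following properties holds for all $A\in\cA$ if and only if
$\gamma=\infty$: harmonic functions are continuous; $P_t$ has a continuous kernel for all
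$t>0$; $P_t$ maps $C(K)$ into $C(K)$ for all $t>0$.
\end{itemize}
If the sum in (a) diverges, or if $\gamma=0$ in (b), there are counterexamples in
$\cA(\Lambda)$ for every $\Lambda>1$.
\end{theorem}

\begin{proof}
Part (a) follows from Theorem \ref{harnack} and from Theorem \ref{nowhere}(ii), applied to
$1+h_\ell$. Part (b) follows from Theorems \ref{cont} and \ref{point}.
\end{proof}

\section{The H\"older Exponent in High Dimension}

Let $\alpha(d,\Lambda)$ be the supremum of those $\alpha$ for which every weak solution of
$\mathrm{div}(A\nabla u)=0$ in an open subset of $\R^d$ is locally $C^\alpha$, whenever $A$ is
measurable and symmetric with eigenvalues in $[1,\Lambda]$.

\begin{theorem}\label{exponent}
For every $\Lambda>1$ there are $c,C>0$ such that
$e^{-Cd}\le\alpha(d,\Lambda)\le Ce^{-cd}$ for all $d\ge3$.
\end{theorem}

\begin{proof}
[Lower bound] Let $N\ge2$. Let $u$ be a solution near the closed ball $\overline B_{N\sqrt d}$
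about $0$, with $0\le u\le1$ on that ball. Take $a_1=\dots=a_d=2N\sqrt d$, and choose the
remaining sides so small that $R_d\le1$ and $\gamma=\infty$. Extend $A$ by the identity.
Extend $u$ from the ball to a function $g\in F$ of the first $d$ coordinates with
$0\le g\le1$. Then $g$ is harmonic in $D(N)$, where we use the notation of Section 4 with
$z=0$ and $r=1$.

Let $x\in D(1)$ and $\tau=\tau_{D(N)}$. By \eqref{disp} and the strong Markov property,
$$(N-1)\sqrt d\,P^x(\tau\le5)\le E^x|\pi_d(X_5-x)|
+E^x\big[|\pi_d(X_5-X_\tau)|;\,\tau\le5\big]\le C\sqrt d .$$
So \eqref{harm} and \eqref{osc1} give $\osc_{B_{\sqrt d}}u\le1-\theta+C_3/N$, with
$C_3=C_3(\Lambda)\ge1$. For $N=2C_3/\theta$ this means that
$$\osc_{B_{\sqrt d}}u\le(1-\theta/2)\osc_{B_{N\sqrt d}}u$$
for all solutions. Scaling and iteration yield
$\alpha(d,\Lambda)\ge\theta/(2\log N)\ge e^{-Cd}$.

[Upper bound] The cone $\{(y,x'):y>-\kappa|x'|\}$ meets the unit sphere in
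$\{\omega_1>-s\}$, where $s=\kappa/\sqrt{1+\kappa^2}$. Let $\lambda$ be the first Dirichlet
eigenvalue of this spherical domain. The cap $\{\omega_1<-s/2\}$ has normalized measure at
most $e^{-ds^2/8}$. The test function $\min\{1,2(\omega_1+s)/s\}$ therefore gives
$\lambda\le8s^{-2}e^{-ds^2/8}$.

The first eigenfunction extends to a positive harmonic function $h$ in the cone which vanishes
on the boundary. It is homogeneous of degree $\alpha>0$, where $\alpha(\alpha+d-2)=\lambda$.
Put
$$u(x)=\sgn(x_1)\,h(|x_1|-\kappa|x'|,x'),\qquad v=\kappa\sgn(x_1)\,x'/|x'| .$$
By the change of variables in Lemma \ref{shear} and odd reflection, $u$ is a weak solution for
$A_v$ on $\R^d$. It is homogeneous of degree $\alpha\le\lambda$, which proves the bound for
large $d$. Increasing $C$ covers the remaining dimensions.
\end{proof}

\section{The Non-linear Equation and BSDE's}

We return to \eqref{pde}, for $u$ with values in $\R^l$. Assume (M1) and the following
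condition.

\medskip
\noindent(H) $\phi$ is bounded and Borel. The Borel function $f(t,x,y,z)$ is uniformly
Lipschitz in $z\in H^l$ and continuous in $y\in\R^l$. It satisfies
$\langle y-y',f(t,x,y,z)-f(t,x,y',z)\rangle\le C|y-y'|^2$, and $f(t,x,y,0)$ is bounded when
$y$ is bounded.

\medskip
We use three results of \cite{Z}, in the symmetric case. Write
$g_t=f(t,\cdot,u_t,A^{1/2}\nabla u_t)$. By \cite[Theorem 3.8]{Z} there is a unique
$u\in C([0,T];L^2)\cap L^2(0,T;F)$ with $u_t=P_{T-t}\phi+\int_t^TP_{s-t}g_s\,ds$, and it is
bounded. By \cite[Proposition 2.8]{Z},
\begin{equation}\label{energy}
|u_t|^2+2\int_t^TP_{s-t}|A^{1/2}\nabla u_s|^2ds
=P_{T-t}|\phi|^2+2\int_t^TP_{s-t}\langle u_s,g_s\rangle\,ds\quad\text{a.e.}
\end{equation}
Let $M$ be the sequence of martingale parts of the coordinates of $X$. By
\cite[Theorem 4.7]{Z}, for $0\le t\le T-s$ we have $P^\mu$-a.s.
\begin{equation}\label{bsde}
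u(s+t,X_t)=\phi(X_{T-s})+\int_t^{T-s}g(s+r,X_r)\,dr
-\int_t^{T-s}\nabla u(s+r,X_r)\cdot dM_r .
\end{equation}

\begin{theorem}\label{nonlinear}
Assume (M1), (H), $A\in\cA(\Lambda)$ and $\gamma>C_0(\Lambda)$. Then $u$ has a version which
is continuous on $[0,T)\times K$. With this version, \eqref{bsde} holds $P^x$-a.s.\ for every
$s<T$ and every $x\in K$.
\end{theorem}

\begin{proof}
Since $|g|\le C(1+|A^{1/2}\nabla u|)$, identity \eqref{energy} and Young's inequality give
\begin{equation}\label{bmo}
\int_t^TP_{s-t}\big(|A^{1/2}\nabla u_s|^2+|g_s|^2\big)\,ds\le C\quad\text{a.e.}
\end{equation}
By the mild equation and the Cauchy--Schwarz inequality,
$\|u_t-P_{s-t}u_s\|_\infty\le C\sqrt{s-t}$ for $t<s$. By Theorem \ref{cont},
$(t,x)\mapsto P_{s-t}u_s(x)$ is continuous on $[0,s)\times K$. Letting $s\downarrow t$ gives a
continuous version of each $u_t$. The same inequality then gives joint continuity.

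Under $P^x$ the law of $X_\varepsilon$ is absolutely continuous for every $\varepsilon>0$. By
the Markov property, the increments of $M$ after time $\varepsilon$ are well defined, and
\eqref{bsde} holds for $t\ge\varepsilon$. Each coordinate of $M$ has a bracket with bounded
density, so $M$ extends to time $0$. By \eqref{bmo}, both integrals in \eqref{bsde} converge in
$L^2(P^x)$ as $t\to0$. The left side converges to $u(s,x)$.
\end{proof}

\section{Examples}

\begin{example}[Polynomial and exponential sides]
If $a_k=k^{-p}$ with $p>1/2$, or $a_k=e^{-k}$, then $R_0<\infty$ and $\gamma=0$. Harnack's
inequality holds for all $A$. Yet for every $\Lambda>1$ some $A\in\cA(\Lambda)$ has a
discontinuous heat kernel. If $a_k=1/(\sqrt k\log(k+1))$, then $R_0=\infty$, and Harnack's
inequality can fail as well.
\end{example}

\begin{example}[The critical scale]
If $a_k=e^{-k!}$, then $\gamma=\infty$, and Theorems \ref{cont} and \ref{nonlinear} apply to all
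uniformly elliptic $A$. If $a_k=\exp(-e^{\lambda k})$, then $\gamma=\lambda$. For
$\lambda>C_0(2)$, continuity holds throughout $\cA(2)$ but fails in $\cA(\Lambda)$ for large
$\Lambda$. Our constants $c_0$ and $C_0$ do not match, so we do not determine the critical
ellipticity ratio.
\end{example}

\begin{example}[Stochastic heat equation]
Let $\mu$ be the law of the Brownian bridge on $L^2(0,1)$. This is a case of (M2). For $A=Id$
the diffusion solves the stochastic heat equation, and its semigroup is strong Feller
\cite{DZ}. By Theorem \ref{nowhere}, even the Feller property is destroyed by an arbitrarily
small H\"older continuous perturbation $A_v-Id$, of rank at most two.
\end{example}

\begin{example}[Infinite dimensional torus]
Identify the endpoints of each interval $[-a_k,a_k]$. All results stated under (M1) remain
true, with the same proofs. In Sections 3 and 4 one centres the fundamental domain at $z$, so
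that the weights and cut-offs are periodic Lipschitz functions. In Section 5 the functions
$\phi_j$ and $\Psi$ depend only on the $|x_k|$, and $|Y^k|$ has the same law on the circle as
on the interval. For the Laplacian on this torus, Harnack's inequality and continuity of the
heat kernel hold for all square summable sides \cite{Be}. So neither property is stable under
passage to a uniformly comparable Dirichlet form.
\end{example}

\end{document}
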